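\documentclass[11pt,a4paper]{article}
\title{\bf Non-existence of suitable weak solutions to the Navier--Stokes equations on a compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cI{\mathcal{I}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\ba{\mathbf{a}}
\def\bb{\mathbf{b}}
\def\bd{\mathbf{d}}
\def\br{\mathbf{r}}
\def\bY{\mathbf{Y}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fw{\mathfrak{w}}
\def\eps{\varepsilon}
\def\div{\operatorname{div}}
\def\Sym{\operatorname{Sym}}
\def\Ric{{\rm Ric}}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
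\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\vspace{-8mm}
\begin{abstract}
We show that the existence theorem for suitable weak solutions of the Navier--Stokes equations, due to Scheffer and to Caffarelli, Kohn and Nirenberg in dimension three, does not extend to compact Riemannian manifolds of arbitrary dimension. For every $r>2$ we construct a compact locally homogeneous manifold and a real analytic initial velocity for which no Leray--Hopf solution belongs to $L^r$ in space and time. There is no external force, and the viscous term is the de Rham--Hodge Laplacian. The proof starts from an explicit solution of a matrix energy inequality, and turns it into an exact solution by means of a sum of squares decomposition.
\end{abstract}

\section{Introduction}

On a compact Riemannian manifold $M$ of dimension $n$ without boundary, consider the Navier--Stokes equations
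\begin{equation}\label{NSE}
\begin{cases}
\partial_t u+\nabla_u u+\square u+\nabla p=0,\\
\div u=0,\quad u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $\square=dd^\ast+d^\ast d$ is the de Rham--Hodge Laplacian, acting on $u$ through the $1$-form $u^\flat$, as in \cite{TW,FL}. The viscosity has been scaled to one. In every dimension there is a global \emph{Leray--Hopf solution}, that is, a weak solution in $L^\infty_tL^2_x\cap L^2_tH^1_x$ which obeys the energy inequality starting from $t=0$. Such a solution is \emph{suitable} if $u\in L^3$ and $p\in L^{3/2}$ locally in space and time, and
\begin{equation}\label{LEI}
(\partial_t-\Delta)\frac{|u|^2}2+\div\Big[\Big(\frac{|u|^2}2+p\Big)u\Big]+|\nabla u|^2+\Ric(u,u)\le0
\end{equation}
in the sense of distributions. Partial regularity theory is based on this inequality.

In the three-dimensional Euclidean setting, suitable solutions exist by the work of Scheffer \cite{Sch77} and Caffarelli, Kohn and Nirenberg \cite{CKN}. The energy controls $u$ in $L^{2+4/n}_{t,x}$, and the proof uses $2+4/n>3$. Dimension four is the borderline case, and there Wu \cite{Wu} obtained a version of \eqref{LEI} with additional concentration measures. For $n\ge5$ the energy does not control the flux in \eqref{LEI}. Particular solutions with a local energy balance are known, such as the forward self-similar ones in \cite{LZZ}. We know of no general existence theorem, and of no counterexample, even for smooth $u_0$.

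A counterexample with smooth data has to blow up, but blow-up is not enough. Singularities have recently been constructed in dimension three for the forced Navier--Stokes equations \cite{OpenAI,LR} and for the Euler equations, see \cite{ABC}. A three-dimensional Leray--Hopf solution lies in $L^{10/3}_{t,x}$, however singular it is, and so does its lift to a product manifold. What is needed is a singularity that concentrates almost as fast as the energy allows. The aim of this paper is to construct one.

\begin{theorem}\label{main}
For every integer $\beta\ge14$ there are a compact connected locally homogeneous Riemannian manifold $M$ without boundary and a real analytic solution $(u,p)$ of \eqref{NSE} on $M\times[0,1)$ such that, for every $r\ge2$ and all $t$ close to $1$,
\begin{equation}\label{growth}
\int_M|u(t)|^r\ge c_r\,(1-t)^{-(r-2)\beta+1/2000},\qquad c_r>0.
\end{equation}
No Leray--Hopf solution with initial value $u(0)$ belongs to $L^{2+2/\beta}(M\times(0,1))$. In particular, none of them is suitable.
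\end{theorem}

Thus no space-time Lebesgue exponent larger than $2$ is available in all dimensions. The manifold is built for the purpose, and its dimension is very large and is not computed. The theorem does not decide the question on $\R^n$ or on flat tori, nor for the deformation Laplacian in place of $\square$.

In Section \ref{geometry} we reduce \eqref{NSE} to a system on a torus. Its unknowns are a velocity, a pressure and several matrices, whose rows are mixed by a solvable group and whose columns are rotated by $SO(K)$. The use of $SO(K)\times\T^K$ to produce prescribed rotations is due to Tao \cite{Tao}, who embedded conservative quadratic ODEs in the Euler equations. Torres de Lizaur \cite{TdL} extended this to polynomial vector fields on spheres, and our use of tensor powers follows the same idea.

Section \ref{tame} introduces the algebra of functions in which we work. In Section \ref{completion} we show that the matrix equations need only be solved as a strict inequality. The surplus is dissipated exactly by oscillations modelled on Nash's spirals \cite{Nash}. Section \ref{subsolution} solves the inequality: an oscillating pressure carries energy towards a point. That the pressure can drive a singularity of the local energy inequality was discovered by Scheffer \cite{Sch85}, and the plan of fixing the energy balance first and the equation afterwards is also found in \cite{TaoNLS}. Theorem \ref{main} is proved in Section \ref{final}, and an algebraic proposition is proved in the Appendix.

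\section{Navier--Stokes equations on locally homogeneous manifolds}\label{geometry}

Fix $m\ge2$. The index $j$ runs over $1,\dots,m+1$ and the index $a$ over $0,\dots,m+1$. The symbols $\nabla$, $\div$ and $\Delta$ refer from now on to the flat torus $\T^{m+1}$ with coordinates $x_j\in\R/2\pi\Z$. None of our unknowns depends on $x_0$, so $\partial_0=0$ on them. Matrices carry the Frobenius inner product, and $\Sym B=(B+B^\top)/2$.

Let $S_0,\dots,S_{m+1}$ be commuting trace-free endomorphisms of a Euclidean space $E$. We assume:
\begin{itemize}
\item[(G1)] the $S_j$ are symmetric, and some lattice in $E$ is preserved by $e^{4\pi S_0^\top}$ and by all $e^{2\pi S_j^\top}$;
\item[(G2)] there is an orthogonal splitting $E=E_0\oplus E_1$, invariant under all $S_a$, with $S_j=0$ on $E_0$.
\end{itemize}
Let $K\ge2$, and regard elements of $E\otimes\R^K$ as matrices with $K$ columns. Put $\cI=(\Z/3\Z)\times\{1,2\}$. For $i\in\cI$ let $\lambda_i\in\{1,2\}$ be its second component. Write $i'\to i$ if the first component of $i$ exceeds that of $i'$ by one.

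Consider the space of points $(x,(y_i,O_i)_{i\in\cI})$ with $x\in\R^{m+2}$, $y_i\in E\otimes\R^K$ and $O_i\in SO(K)$. Divide it by the lattice translations of the columns of the $y_i$, and by the maps
$$x_a\mapsto x_a+T_a,\quad y_i\mapsto e^{T_aS_a^\top}y_i\qquad(T_0=4\pi,\ T_j=2\pi).$$
The quotient $M$ is a compact connected manifold which fibres over $\T^{m+1}$. The forms $dx_a$ and
$$\alpha_i=e^{-\sum_ax_aS_a^\top}(dy_i)\,O_i,\qquad\omega_i=O_i^{-1}dO_i$$
descend to $M$ and give a coframe, with
\begin{equation}\label{MC}
d\alpha_i=-\sum_adx_a\wedge S_a^\top\alpha_i-\alpha_i\wedge\omega_i,\qquad d\omega_i=-\omega_i\wedge\omega_i.
\end{equation}

Let $A_{ii'}:E\otimes\R^K\to\mathfrak{so}(K)$ be linear maps which vanish on $E_1\otimes\R^K$, with $A_{ii'}=0$ unless $i'\to i$. Define an inner product on $1$-forms as follows.
\begin{itemize}
\item The $dx_a$ and the entries of all the $\alpha_i$ are orthonormal.
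\item The entries above the diagonal of all the $\omega_i$ are orthogonal to each other and to the $dx_a$. Those of $\omega_i$ have squared length $\lambda_i/(K-1)$.
\item The inner product of $\omega_i$ with $\<\eta,\alpha_{i'}\>$ is $A_{ii'}(\eta)$.
\end{itemize}
For fixed $K$ this is positive definite if the $A_{ii'}$ are small, which we assume. The metric and the structure equations have constant coefficients, so $M$ is real analytic and locally homogeneous.

Given $w=(w_a)=(P,v)$, where $P=w_0$ and $v$ is a vector field on $\T^{m+1}$, set
$$D_t=\partial_t+v\cdot\nabla,\qquad L=D_t-\Delta.$$

\begin{proposition}\label{reduction}
Let $w$, $p$ and $\eta_i\in E\otimes\R^K$ be smooth time-dependent functions on $\T^{m+1}$, and put $\xi_i=\sum_{i'}A_{ii'}(\eta_{i'})$. Assume that $\div v=0$ and
\begin{align}
Lw_a+\partial_ap&=-\sum_i\<S_a\eta_i,\eta_i\>,\label{R1}\\
L\eta_i+\sum_a(S_a^\top S_a-w_aS_a)\eta_i+\lambda_i\eta_i&=\eta_i\xi_i,\label{R2}\\
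\sum_{i'}A_{ii'}\big((S_0^\top S_0+\lambda_{i'})\eta_{i'}\big)&=0.\label{R3}
\end{align}
Then $u^\flat=\sum_aw_a\,dx_a+\sum_i\<\eta_i,\alpha_i\>$ and $p$ solve the Navier--Stokes equations on $M$. Moreover $dx_a(u)=w_a$ and $|u|^2=|w|^2+\sum_i|\eta_i|^2$.
\end{proposition}

\begin{proof}
The definition of the metric gives $dx_a(u)=w_a$, $\alpha_i(u)=\eta_i$ and $\omega_i(u)=\xi_i$. By \eqref{MC},
$$du^\flat=\sum_adw_a\wedge dx_a+\sum_{i,a}dx_a\wedge\<(\partial_a-S_a)\eta_i,\alpha_i\>-\sum_i\<\eta_i,\alpha_i\wedge\omega_i\>.$$
We insert this in $(\nabla_uu)^\flat=\iota_udu^\flat+\frac12d|u|^2$. Since $\omega_i$ is antisymmetric, $\<\eta_i,\eta_i\omega_i\>=0$, and we find
\begin{equation}\label{convection}
\begin{split}
(\nabla_uu)^\flat={}&\sum_a\Big(v\cdot\nabla w_a+\sum_i\<S_a\eta_i,\eta_i\>\Big)dx_a\\
&+\sum_i\Big\<v\cdot\nabla\eta_i-\sum_aw_aS_a\eta_i-\eta_i\xi_i,\ \alpha_i\Big\>.
\end{split}
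\end{equation}

The function $d^\ast u^\flat$ and the coefficients of $d^\ast du^\flat$ are functions on $\T^{m+1}$. They can therefore be computed by testing against functions and forms whose coefficients live on $\T^{m+1}$. In this way $d^\ast u^\flat=-\div v=0$. We claim that
\begin{equation}\label{viscous}
d^\ast du^\flat=-\sum_a\Delta w_a\,dx_a+\sum_i\Big\<\Big(-\Delta+\sum_aS_a^\top S_a+\lambda_i\Big)\eta_i,\ \alpha_i\Big\>.
\end{equation}
Both sides have the same pairing with $\phi\,dx_a$, because $\div v=0$.

Next we test against $\<\phi,\alpha_i\>$, with $\phi$ matrix-valued. By (G1),
$$\sum_a(\partial_a-S_a)^\ast(\partial_a-S_a)=-\Delta+\sum_aS_a^\top S_a.$$
The relations $i'\to i$ and $i\to i'$ never hold together. Hence $\alpha_i\perp\omega_i$, and $\alpha_{i'}\wedge\omega_{i'}\perp\alpha_i\wedge\omega_i$ for $i'\ne i$. The squares of the elementary antisymmetric matrices add up to $-(K-1)I$, so the inner product of $\<\eta_i,\alpha_i\wedge\omega_i\>$ and $\<\phi,\alpha_i\wedge\omega_i\>$ is $\lambda_i\<\eta_i,\phi\>$. This agrees with \eqref{viscous}.

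Finally we test against $\phi\,\omega_i$. Every term of $du^\flat$ is orthogonal to $\omega_i\wedge\omega_i$, and $A_{ii'}\circ S_j=0$ by (G2). So the inner product of $d^\ast du^\flat$ with $\omega_i$ is $-\sum_{i'}A_{ii'}(\Delta\eta_{i'})$. By \eqref{R3}, the right side of \eqref{viscous} gives the same value. This proves \eqref{viscous}, and \eqref{NSE} follows from \eqref{convection}, \eqref{R1} and \eqref{R2}.
\end{proof}

\section{Tame functions}\label{tame}

Fix $\beta\ge14$ and put $m=4000\beta+1$. We now write $x=(x_1,\dots,x_m)$ and $s=x_{m+1}$. The singularity will appear at $x=0$, $t=0$. Set
$$R=\sum_{j=1}^m\frac{1-\cos x_j}{1+m^{-1}+\cos x_j},\qquad\vartheta=R^{1000},$$
$$X=(\sin x_j,\,1-\cos x_j)_{j\le m},\qquad\bb=(\sin x_j)_{j\le m}.$$
Near the origin, $R$ is a positive multiple of $|x|^2$ up to terms of order four. At any other critical point, some number $l\ge1$ of the coordinates equal $\pi$ and the rest vanish. There the Hessian is invertible, $R=2ml$, and $\Delta R\le-2m^2l+m/2\le-R$. Consequently
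\begin{equation}\label{critical}
\Delta\vartheta<-(1+\vartheta)\quad\text{at every critical point }x\ne0.
\end{equation}

Define
$$\tau=1-e^t,\quad Q=\tau+\vartheta,\quad\rho=\tau+2\vartheta,\quad\sigma=\frac Q\rho,\quad\ell=\rho^{1/2000},\quad\Gamma=\frac1Q+\frac{|\nabla\vartheta|^2}{Q^2}.$$
We work on the connected set $\Omega=\{Q>0\}\subset\T^{m+1}\times\R$, which contains $\{t<0\}$. The larger set is needed because we shall produce polynomial identities, and these persist under analytic continuation. On $\Omega$ the functions $\rho$ and $e^t$ are bounded, and
$$0<\sigma\le1,\qquad\vartheta=(1-\sigma)\rho,\qquad\tau=(2\sigma-1)\rho.$$

With an integer $k\ge1$ and a number $q_0>0$, both chosen later, put
$$\gamma=\big((\sigma-\tfrac34)^2+\ell^2\big)^{1/2},\qquad\zeta_\pm=2\big(\gamma\pm(\sigma-\tfrac34)\big),\qquad\varpi=\frac{\rho^{16}}{\rho^{16}+Q^8},$$
\begin{equation}\label{qV}
q=q_0\big(\tau+\rho(3\zeta_-)^{200}\big)^{-1/20},\qquad\sqrt V=(1+\sigma)^k\rho^{14-\beta}\big(Q^2\rho^{-16}+Q^{-6}\big).
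\end{equation}
The functions $\zeta_\pm$ are smoothed positive and negative parts of $4\sigma-3$, and $\zeta_+\zeta_-=4\ell^2$. Treating $\sigma\ge5/8$ and $\sigma\le5/8$ separately, we see that $2\sigma-1+(3\zeta_-)^{200}\ge1/4$. Thus $q$ is comparable to $\ell^{-100}$. It will be the phase of the pressure, and $V$ will be the energy density. Let $\Phi_1,\dots,\Phi_{l_0}$ be the components of
\begin{equation}\label{phases}
\log Q,\qquad Q^{1/2}X/\rho,\qquad\nabla\vartheta\,(Q+|\nabla\vartheta|^2)^{-1/2}.
\end{equation}

Let $\cX$ be the product of $\Omega$ and a torus with angles $\theta,\theta_1,\dots,\theta_{l_0},\upsilon$. Extend each $\partial\in\{\partial_j,\partial_t\}$ to $\cX$ by
$$\partial\theta=\partial q,\qquad\partial\theta_l=\partial\Phi_l,\qquad\partial\upsilon=0.$$
These vector fields commute. A differential identity on $\cX$ gives one on $\Omega$ when we set $\theta=q$, $\theta_l=\Phi_l$ and keep $\upsilon$ constant.

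By the algebra \emph{generated with powers} by a list of functions, we mean the smallest real algebra containing the list which contains all rational powers of each of its elements with positive infimum. We use three such algebras of bounded functions on $\cX$.
\begin{itemize}
\item $\cS$ is generated with powers by the sines and cosines of the $x_j$ and of $\upsilon$, and by $e^t$, $\ell$, $\sigma$, $X/\ell$, $\gamma$, $\ell/\gamma$, $(\sigma-\frac34)/\gamma$ and $\varpi$.
\item $\cS'$ is generated with powers by $\cS$, $\cos\theta$ and $\sin\theta$.
\item $\cT$ is generated with powers by $\cS'$, $\cos\theta_l$, $\sin\theta_l$, $e^{t/2}$, $\sigma^{1/2}$ and the entries of the unit vector $(Q^{1/2},\nabla\vartheta)(Q+|\nabla\vartheta|^2)^{-1/2}$.
\end{itemize}
Elements of $\cT$ are called \emph{tame}. If $\mathsf w$ is a product of integer powers of $\ell,\sigma,\zeta_\pm,V$, then $O_s(\mathsf w)$ denotes an element of $\mathsf w\cS$ and $O(\mathsf w)$ an element of $\mathsf w\cS'$. These symbols thus express membership in an algebra as well as a bound. They apply entrywise to matrices and coefficientwise to trigonometric polynomials.

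We have $\partial_j\vartheta/\rho=O_s(\ell^{-1})$, and
\begin{gather*}
\partial_j\sigma=(1-2\sigma)\frac{\partial_j\vartheta}\rho,\qquad\partial_t\sigma=-e^t\,\frac{1-\sigma}\rho,\\
\partial\zeta_\pm=\frac{\zeta_\pm}\gamma\Big(\pm\partial\sigma+\frac{\zeta_\mp}2\,\partial\log\ell\Big),\qquad\partial\varpi=-\varpi(1-\varpi)\,\partial\log\frac{Q^8}{\rho^{16}}.
\end{gather*}
Differentiating the generators now gives the rules
\begin{equation}\label{rules}
\begin{aligned}
\partial_jO_s(\mathsf w)&=O_s(\mathsf w\sigma^{-1}\ell^{-2}),&\partial_tO_s(\mathsf w)&=O_s(\mathsf w\ell^{-1}/Q),\\
\partial_jO(\mathsf w)&=O(\mathsf w\sigma^{-1}\ell^{-102}),&\partial_tO(\mathsf w)&=O(\mathsf w\ell^{-101}/Q).
\end{aligned}
\end{equation}
The generators of $\cS$ other than $\varpi$ have spatial derivatives in $\ell^{-2}\cS$. In particular,
\begin{equation}\label{flat}
\nabla q=O_s(\zeta_-^{200}\ell^{-102}),\qquad\nabla^2q=O_s(\ell^{-104}),\qquad\zeta_+^{200}\,\nabla q=O_s(\ell^{298}).
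\end{equation}
Since $\bb=O_s(\ell)$ and $\zeta_\pm/\gamma\in\cS$, the following first derivatives lose no power of $\ell$:
\begin{equation}\label{noloss}
\begin{gathered}
\rho\,\partial_t\text{ and }\bb\cdot\nabla\text{ send }\sigma,\ \zeta_\pm,\ \log\rho,\ \log q\text{ into }\cS,\\
Q\,\partial_t\log V\in\cS,\qquad\sigma\,\bb\cdot\nabla\log V\in\cS.
\end{gathered}
\end{equation}

\begin{lemma}\label{stable}
The derivations $\delta_j=\Gamma^{-1/2}\partial_j$ and $\delta_t=Q^2\partial_t$ preserve $\cT$, and they send $\log Q$, $\log\Gamma$ and $\log V$ into $\cT$. The function $W=\Gamma^{-1}\sum_l|\nabla\Phi_l|^2$ is tame, and $\inf W>0$.
\end{lemma}

\begin{proof}
The unit vector in the definition of $\cT$ has entries $(Q\Gamma)^{-1/2}$ and $\delta_j\log Q$. It follows that
\begin{equation}\label{Gamma}
\Gamma^{-1/2}\in\ell^{1000}\cT,\qquad Q^{-1}\in\Gamma\cT,\qquad\Gamma^{1/2}\in Q^{-1}\cT.
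\end{equation}
Together with the formulas above, this deals with the generators of $\cS'$, with $e^{t/2}$ and $\sigma^{1/2}$, and with $\log Q$ and $\log V$. For $U=(Q^{1/2},\nabla\vartheta)$, the vectors $\delta_jU/|U|$ and $\delta_tU/|U|$ are tame; for instance $\delta_j\nabla\vartheta/|U|=(Q\Gamma)^{-1}\partial_j\nabla\vartheta$. This deals with $U/|U|$ and $\log\Gamma$. Lastly, $\delta_t(Q^{1/2}X/\rho)$ is tame, and so is
\begin{equation}\label{middle}
\delta_j(Q^{1/2}X/\rho)=(Q\Gamma)^{-1/2}\Big[\sigma\,\partial_jX+\big(\tfrac12-2\sigma\big)X\,\frac{\partial_j\vartheta}\rho\Big].
\end{equation}

Suppose that $W\to0$ along a sequence. The phase $\log Q$ gives $Q\Gamma\to1$. The differential of $X$ is an isometry on $\R^m$, and the second term in \eqref{middle} has rank at most one, so $\sigma\to0$. Then $\vartheta/\rho\to1$ and $|X||\nabla R|/R\to0$. Along a subsequence, $x$ therefore tends to a critical point other than $0$. The $\delta_j$-derivatives of the last group in \eqref{phases} then tend to the Hessian of $\vartheta$ at that point. This Hessian is invertible, a contradiction.
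\end{proof}

The next result is proved in the Appendix.

\begin{proposition}\label{sphere}
Given finitely many tame functions, there is a row vector $Y$ of real analytic functions on $\cX$ such that $|Y|=1$, the first entry of $Y$ is a nonzero constant, and the algebra $\R[Y]$ of polynomials in the entries of $Y$ contains the given functions and is preserved by the $\delta_j$ and $\delta_t$.
\end{proposition}

\section{From subsolutions to solutions}\label{completion}

Let $S_a$ satisfy (G1) and (G2), and put $\eps=\eps_0\sin^2\upsilon$ with a constant $\eps_0>0$. Consider real analytic functions $w=(P,v)$, $p$ and $H$ on $\cX$, where $H$ is an invertible matrix of size $\dim E$. Put
$$M_j=H^{-1}\partial_jH,\qquad\cF=H^{-1}\Big[LH+\sum_a(S_a^\top S_a-w_aS_a)H\Big].$$
We call $(w,p,H)$ a \emph{subsolution} if the following conditions hold:
\begin{itemize}
\item[(a)] $\div v=0$, and $\eps Lw_a+\partial_ap=-\<S_aH,H\>$ for all $a$;
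\item[(b)] $Q^2v$, $QM_j$ and $Q^3\cF$ are tame;
\item[(c)] for $\lambda=1,2$, the matrix $T_\lambda=-\Gamma^{-1}(\Sym\cF+\lambda I)$ is tame and uniformly positive definite;
\item[(d)] $Q^{-3}H_0/|H_0|^2$ is tame, where $H_0$ consists of the rows of $H$ belonging to $E_0$.
\end{itemize}

\begin{theorem}\label{exact}
Let $(w,p,H)$ be a subsolution, and fix $\upsilon$ so that $\eps$ is positive and sufficiently small. Then a manifold of the type in Section \ref{geometry} carries a real analytic solution of the Navier--Stokes equations for $t<0$, with $dx_a(u)=w_a$ and $|u|^2=|w|^2+\eps^{-1}|H|^2$.
\end{theorem}

\begin{proof}
We look for $\eta_i=(6\eps)^{-1/2}HZ$, where $Z$ depends on $\lambda=\lambda_i$ and $ZZ^\top=I$. By (a), equation \eqref{R1} then holds with pressure $p/\eps$. Equation \eqref{R2} becomes
\begin{equation}\label{Zeq}
LZ-2\sum_jM_j\partial_jZ+(\cF+\lambda)Z=Z\xi.
\end{equation}
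The angle $\upsilon$ remains a variable until the end of the proof.

\emph{Step 1: generators.} Choose $c>0$ with $T_\lambda/W\ge2cI$ for $\lambda=1,2$. The Cholesky factors of $T_\lambda/W-cI$ are tame. Apply Proposition \ref{sphere} to their entries, to the functions in (b) and (d), and to
$$Q,\quad Q\Gamma^{1/2},\quad\delta_j\log\Gamma,\quad1/W,\quad\cos\theta_l,\quad\sin\theta_l.$$
Then $Q\partial_j$ and $Q^3L$ preserve $\R[Y]$, and $|\nabla Y|^2/(\Gamma W)\in\R[Y]$.

Take $d_0$ large and put $\bY=I\otimes Y^{\otimes d_0}$, so that
$$\bY\bY^\top=I,\qquad(\partial_j\bY)\bY^\top=0,\qquad\sum_j\partial_j\bY\,\partial_j\bY^\top=d_0|\nabla Y|^2I.$$
As $Y$ has a nonzero constant entry, the entries of $Y^{\otimes d_0}$ span all polynomials in $Y$ of degree at most $d_0$. Each Cholesky factor is therefore of the form $\bY B_\lambda$ with a constant matrix $B_\lambda$. Hence
$$\frac{T_\lambda}W=\bY(cI+B_\lambda B_\lambda^\top)\bY^\top,\qquad\frac{|\nabla Y|^2}{\Gamma W}\,I=\bY B'\bY^\top$$
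for some constant symmetric matrix $B'$.

\emph{Step 2: dissipating the surplus.} Choose $\kappa\in(0,1)$ small, and then an integer $n_0$ large, so that
$$C_\lambda=\frac{l_0}{\kappa n_0^2}\big(cI+B_\lambda B_\lambda^\top-\kappa(d_0+1)B'\big)$$
satisfies $0\le C_\lambda\le I$ for $\lambda=1,2$. Form $Z_0$ by placing side by side the block $\sqrt{1-\kappa}\,I$ and, for $l=1,\dots,l_0$, the blocks
$$\sqrt{\kappa/l_0}\ \Big(\bY C_\lambda^{1/2}\cos n_0\theta_l,\ \ \bY C_\lambda^{1/2}\sin n_0\theta_l,\ \ \bY(I-C_\lambda)^{1/2}\Big).$$
Its entries lie in $\R[Y]$. We have $Z_0Z_0^\top=I$, $(\partial_jZ_0)Z_0^\top=0$ and
\begin{equation}\label{dump}
\sum_j\partial_jZ_0\,\partial_jZ_0^\top=\kappa d_0|\nabla Y|^2I+\frac{\kappa n_0^2}{l_0}\,\Gamma W\,\bY C_\lambda\bY^\top=\Gamma T_\lambda-\kappa|\nabla Y|^2I.
\end{equation}
Applying $L$ to $Z_0Z_0^\top=I$ shows that the left side equals $\Sym((LZ_0)Z_0^\top)$. So the matrix
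$$Z_1=LZ_0-2\sum_jM_j\partial_jZ_0+\big(\cF+\lambda+\kappa|\nabla Y|^2\big)Z_0$$
satisfies $\Sym(Z_1Z_0^\top)=0$. It follows that $Z_1=Z_0\xi_0$, where
$$\xi_0=Z_0^\top Z_1-Z_1^\top Z_0-Z_0^\top Z_1Z_0^\top Z_0$$
is antisymmetric and has entries in $Q^{-3}\R[Y]$.

\emph{Step 3: supplying monomials.} For an integer $d\ge1$ put
$$y=\big(\sqrt{1-\kappa/d},\ \sqrt{\kappa/d}\;Y\big),\qquad Z=Z_0\otimes y^{\otimes d}.$$
Then $|y|=1$ and $d\,|\nabla y|^2=\kappa|\nabla Y|^2$. Also $Ly=|\nabla y|^2y+y'$ with $y'\perp y$. By the product rule, the left side of \eqref{Zeq} is $Z_1\otimes y^{\otimes d}=Z(\xi_0\otimes I)$, plus terms of three kinds:
\begin{itemize}
\item one factor $y$ is replaced by $y'$;
\item one factor $y$ is replaced by $\partial_jy$, and $Z_0$ by $-2(\partial_jZ_0+M_jZ_0)$;
\item two factors $y$ are replaced by $\partial_jy$, with coefficient $-2$.
\end{itemize}
In each of these, some factor $y$ is replaced by a vector $z\perp y$. Since $Z_0Z_0^\top=I$ and $yy^\top=1$, the term can be written as $Z(B\otimes y^\top z)$. Here $y^\top z$ acts on that factor, and $B$ acts on at most one other factor. As $yz^\top=0$, the term also equals
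$$Z\,(B\otimes y^\top z-B^\top\otimes z^\top y),$$
and the matrix in brackets is antisymmetric. So \eqref{Zeq} holds with an antisymmetric $\xi=\xi^{(\lambda)}$.

Every summand of $\xi^{(\lambda)}$ acts on at most two tensor factors. Hence the entries of $\xi^{(\lambda)}$ lie in $Q^{-3}\cV$, where $\cV\subset\R[Y]$ is a finite-dimensional space which \emph{does not depend on $d$}.

\emph{Step 4: the metric.} For $f\in\cV$ write
$$Q^{-3}f=\big\<H_0,\ fQ^{-3}H_0/|H_0|^2\big\>.$$
The entries of the second matrix are polynomials in $Y$ of degree bounded independently of $d$. Fix $d$ above this bound, and let $K$ be the number of columns of $Z$. The entries of $\xi^{(\lambda)}$ are now linear combinations, with constant coefficients, of the entries of $H_0\otimes y^{\otimes d}$.

The first block of $Z_0$ contributes to every $\eta_{i'}$ the same columns, namely $\sqrt{(1-\kappa)/(6\eps)}\;H\otimes y^{\otimes d}$. So there are linear maps $A^{(\lambda)}:E\otimes\R^K\to\mathfrak{so}(K)$, independent of $\upsilon$, which involve only these columns and the rows in $E_0$, such that
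$$\xi^{(\lambda)}=\sqrt\eps\,A^{(\lambda)}(\eta_{i'})\quad\text{for all }i'.$$
Put $\Sigma=S_0^\top S_0$. For $i'\to i$ define
$$A_{ii'}=\begin{cases}\sqrt\eps\,A^{(\lambda_i)}\circ(\Sigma+2),&\lambda_{i'}=1,\\-\sqrt\eps\,A^{(\lambda_i)}\circ(\Sigma+1),&\lambda_{i'}=2.\end{cases}$$
Then $\xi_i=\xi^{(\lambda_i)}$. Condition \eqref{R3} holds because $(\Sigma+2)(\Sigma+1)-(\Sigma+1)(\Sigma+2)=0$. Neither $K$ nor $A^{(\lambda)}$ depends on $\upsilon$, so the metric is positive definite for small $\eps>0$. We fix such a value, set $\theta=q$ and $\theta_l=\Phi_l$, and apply Proposition \ref{reduction} for $t<0$.
\end{proof}

\section{A concentrating subsolution on the torus}\label{subsolution}

The constants will be chosen in the order $k,\epsilon,q_0,\mu,\eps_1,C,\eps_0$, each depending on the earlier ones.

\subsection{The matrices $S_a$}

For $0<\epsilon\le1/10$ and $z\in\mathbb C$ put
$$B=\begin{pmatrix}\sqrt{1-\epsilon}&0\\0&\sqrt\epsilon\end{pmatrix},\quad J_1=B\begin{pmatrix}0&-1\\1&0\end{pmatrix}B^{-1},\quad[z]=\frac1{1-2\epsilon}\begin{pmatrix}{\rm Re}\,z&{\rm Im}\,z\\{\rm Im}\,z&-{\rm Re}\,z\end{pmatrix},$$
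and let $J=\frac12J_1\oplus J_1$. To a trigonometric polynomial $F(\varphi)=z_0+{\rm Re}(z_1e^{i\varphi}+z_2e^{2i\varphi})$, with $z_0$ real, we attach the symmetric $4\times4$ matrix
$$\Theta[F]=B\big((1-\epsilon)z_0I+[z_1]\big)B\ \oplus\ B\big(\epsilon z_0I+[z_2]\big)B.$$
Direct computation gives
\begin{equation}\label{Theta}
\begin{gathered}
{\rm tr}\,\Theta[F]=F(0),\qquad J\Theta[F]+\Theta[F]J^\top=\Theta[F'],\\
\pm\Theta[\cos]\le C_\epsilon\Theta[1],\qquad C_\epsilon=\frac1{(1-\epsilon)(1-2\epsilon)}\le2.
\end{gathered}
\end{equation}

Let $N=20\beta+10$ and $E_\ast=(\R^2)^{\otimes N}\otimes\R^4$. Let $D=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and let $D_N$ be the sum of its actions on the $N$ factors $\R^2$. Put
$$c_0=\frac1{2\pi}\log\frac{3+\sqrt5}2,\qquad\cC=\{0,\pm c_0e_1,\dots,\pm c_0e_{m+1}\}\subset\R^{m+1},\qquad m'=|\cC|.$$
We take $E=\bigoplus_{c\in\cC}E_\ast$. On the summand indexed by $c$ we set
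$$S_0=D_N\otimes I+I\otimes J,\qquad S_j=c_jI.$$
Condition (G2) holds, with $E_0$ the summand $c=0$. For (G1), note that $e^{4\pi J}=I$, that $e^{4\pi D^\top}$ preserves $\Z\times4\pi\Z$, and that ${\rm diag}(e^{2\pi c_0},e^{-2\pi c_0})$ is conjugate to $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Tensor products and direct sums of the corresponding lattices give the required lattice.

Our subsolution has the form
\begin{equation}\label{ansatz}
H=e^{-Ct}\bigoplus_{c\in\cC}H^c,\qquad H^c=|g|^{-N}g^{\otimes N}\otimes h_c,\qquad g=e^{qD}.
\end{equation}
Here $C$ is a positive integer, and $h_c$ is the Cholesky factor in $h_ch_c^\top=\Theta[F_c]$, for polynomials $F_c$ to be defined. Since $|g|^2=q^2+2$ and $\<Dg,g\>=q$, we obtain from \eqref{Theta}
\begin{equation}\label{forces}
|H^c|^2=F_c(0),\qquad\<S_0H^c,H^c\>=\frac{Nq}{q^2+2}F_c(0)+\frac12F_c'(0).
\end{equation}

\subsection{Velocity, pressure and balance of forces}

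For $0<\mu\le1$ define
$$\chi_0=\frac\mu{\mu+\rho}\,\sigma^5\zeta_+^{200},\qquad\Pi=\chi_0\,\ell^{20}V,\qquad\ba=\frac{m'}{100}\,\frac{\chi_0}{\ell^{20}q}\,\bb.$$
With an auxiliary angle $\psi$, which is held fixed under $\nabla$ and $\partial_t$, put
$$p^0(\psi)=\Pi\sin(\psi-s),\qquad\bd^0(\psi)=\big(\ba\cos(\psi-s),\ (\div\ba)\sin(\psi-s)\big).$$
The last component of a vector is in the $s$ direction. The field
$$\bd=\big(-\partial_s(\ba\sin(\theta-s)),\ \div_x(\ba\sin(\theta-s))\big)=\bd^0(\theta)+\big(0,\ (\ba\cdot\nabla q)\cos(\theta-s)\big)$$
is divergence free. We set
\begin{equation}\label{vP}
v=\partial_t\bd,\qquad P=D_tq,\qquad p=e^{-2Ct}\,\Pi\sin(\theta-s).
\end{equation}

By \eqref{rules} and \eqref{flat},
$$\bd^0=O_s(\zeta_+^{200}\sigma^4\ell^{78}),\qquad\nabla p^0=O_s(V\sigma^4\ell^{18}),\qquad\bd-\bd^0(\theta)=O(\sigma^5\ell^{378}).$$
Differentiating the two parts of $\bd$ separately, and using \eqref{flat} and \eqref{noloss}, we get
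\begin{equation}\label{vbounds}
\begin{aligned}
v&=O(\sigma^4\ell^{-23}/Q),&v\cdot\nabla q&=O(\sigma^4\ell^{175}/Q),\\
P&=O(\ell^{-100}/\rho),&v-P\,\partial_\psi\bd^0(\theta)&=O(\sigma^4\ell^{77}/Q).
\end{aligned}
\end{equation}
As $D_t\theta=P$, it follows that
\begin{equation}\label{Dt}
D_tO_s(\mathsf w)=O(\mathsf w\ell^{-25}/Q),\qquad D_tO(\mathsf w)=O(\mathsf w\ell^{-101}/Q).
\end{equation}
Moreover $w=O(Q^{-2})$, $Lw=O(Q^{-4})$ and $V^{-1}=O_s(Q^{12})$. Thus $Lw=O(VQ^8)$.

Put $G_c(\psi)=V-c\cdot\nabla p^0(\psi)/(2c_0^2)$, so that
$$\sum_cG_c=m'V,\qquad\sum_cc\,G_c=-\nabla p^0.$$
The mean over $\psi$ of $2\,\partial_\psi\bd^0\cdot\nabla p^0$ is $-\div(\Pi\ba)$. Hence there is a trigonometric polynomial $G_\ast(\psi)$, of mean zero and degree at most two, with
$$m'\,\partial_\psi G_\ast=-\partial_\psi\bd^0\cdot(m'\nabla V+2\nabla p^0)-\div(\Pi\ba).$$
Write $\eps'=\eps e^{2Ct}$ and define, with $\psi=\theta+\varphi$,
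\begin{equation}\label{Fc}
\begin{split}
F_c(\varphi)={}&G_c(\psi)+\big(\bd^0(\psi)-\bd^0(\theta)\big)\cdot(\nabla-2c)G_c(\psi)\\
&+G_\ast(\psi)+(f_1+f_2)\sin\varphi-\frac{c\cdot\br}{2c_0^2},
\end{split}
\end{equation}
where
\begin{gather*}
f_1=\frac{\div(\Pi\ba)}{m'}-\frac{2NqV}{q^2+2},\qquad f_2=-\frac{2Nq\,G_\ast(\theta)}{q^2+2}-\frac{2\eps'LP}{m'},\\
\br=\Pi\cos(\theta-s)\,\nabla q+\eps'Lv.
\end{gather*}
Summing over $c$ gives
\begin{gather*}
\sum_cc\,F_c(0)=-e^{2Ct}\nabla p-\eps'Lv,\qquad\sum_cF_c(0)=m'\big(V+G_\ast(\theta)\big),\\
\sum_cF_c'(0)=m'(f_1+f_2)-\div(\Pi\ba).
\end{gather*}
By \eqref{forces}, these identities give condition (a), as soon as the $\Theta[F_c]$ are positive definite.

The second and third terms in \eqref{Fc} are $O(V\sigma^3\ell^{76})$. By \eqref{noloss} and \eqref{flat},
\begin{equation}\label{fbounds}
f_1=O_s(V\ell^{100}),\qquad f_2=O(V\sigma^3\ell^{176}),\qquad\br=O(V\sigma^5\ell^{318}).
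\end{equation}
Therefore
\begin{equation}\label{Fhat}
\frac{F_c}V=1-\frac{2Nq}{q^2+2}\sin\varphi+O(\sigma^3\ell^{18}).
\end{equation}
Once $k$ and $\epsilon$ are fixed, we make the middle term uniformly small by taking $q_0$ large. The part of the remainder without $\eps'$ is bounded by a constant independent of $\mu$ times $\ell\mu/(\mu+\rho)\le\mu^{1/2000}$. We make it small by the choice of $\mu$. The part with $\eps'$ is small provided that
\begin{equation}\label{eps}
|\eps'|+|\partial_t\eps'|\le\eps_1
\end{equation}
with $\eps_1$ small. We thus arrange that $\frac12\Theta[1]\le\Theta[F_c/V]\le2\Theta[1]$. Then $h_c/\sqrt V$ and its inverse have entries in $\cS'$. The estimates on $H^c$ below involve $C$ and $\eps_0$ only through \eqref{eps}.

\subsection{The energy inequality}

The second term in \eqref{Fc} removes the large advection terms, as the next lemma shows.

\begin{lemma}\label{transport}
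Let $\cD_c=D_t-P\partial_\varphi-2c\cdot v$. Then
$$\cD_cF_c=\partial_tV-Pf_1\cos\varphi+O(V\ell/Q).$$
\end{lemma}

\begin{proof}
On a trigonometric polynomial in $\psi=\theta+\varphi$, the operator $D_t-P\partial_\varphi$ differentiates only the coefficients. Hence
$$\cD_cG_c=\partial_tV+v\cdot(\nabla-2c)G_c+O(V\ell^{17}/Q).$$
By \eqref{Dt} and \eqref{vbounds}, $\cD_c$ sends the second term of \eqref{Fc} to
$$-P\,\partial_\psi\bd^0(\theta)\cdot(\nabla-2c)G_c+O(V\ell^{51}/Q).$$
Since $(\nabla-2c)G_c=O_s(V\sigma^{-1}\ell^{-2})$, the two terms containing this factor add up to $O(V\ell^{75}/Q)$, by the last estimate in \eqref{vbounds}. In the same way $\cD_cG_\ast=O(V\ell^{51}/Q)$. By \eqref{fbounds}, the remaining terms contribute $-Pf_1\cos\varphi+O(V\ell^{75}/Q)$.
\end{proof}

Let $\cF^c$ be defined like $\cF$, with $H^c$ in place of $H$. Then $\cF=\bigoplus_c\cF^c-CI$.

\begin{proposition}\label{inequality}
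The matrices $\Gamma^{-1}\Sym\cF^c$ are tame. If $k$ is large and then $\epsilon$ is small, there are constants $c_1,C_1>0$, uniform under \eqref{eps}, such that
$$-\Sym\cF^c\ge(c_1\Gamma-C_1)I.$$
\end{proposition}

\begin{proof}
Write $H^c=\sqrt V\,\hat H$ and $h_c=\sqrt V\,\hat h$. From \eqref{Fhat}, \eqref{flat} and $g^{-1}\partial g=(\partial q)D$ we obtain
\begin{equation}\label{Hhat}
\hat H^{-1}\nabla\hat H=O(\ell^{-102}),\quad\hat H^{-1}\Delta\hat H=O(\ell^{-204}),\quad\hat H^{-1}\partial_t\hat H=O(\ell^{-101}/\rho).
\end{equation}
The matrix $g$ commutes with $D$, and $g^{-1}D^\top g$ is quadratic in $q$. So
\begin{equation}\label{conj}
\hat H^{-1}S_a\hat H=O(1),\qquad\hat H^{-1}S_a^\top S_a\hat H=O(\ell^{-200}).
\end{equation}
Since $(D_t-PD_N)g^{\otimes N}=0$, formula \eqref{Theta} gives
$$2\Sym\Big[(H^c)^{-1}\Big(D_t-\sum_aw_aS_a\Big)H^c\Big]=-\frac{2NqP}{q^2+2}+h_c^{-1}\Theta[\cD_cF_c]h_c^{-\top},$$
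where identity factors are omitted. We combine this with Lemma \ref{transport}, \eqref{Hhat}, \eqref{conj} and \eqref{Gamma}, and use $\hat h^{-1}\Theta[1]\hat h^{-\top}=I+O(\ell)$. Modulo $\ell\Gamma\cT$, the result is
\begin{equation}\label{slack}
-2\Sym\cF^c\equiv2\,\frac{(\Delta-\partial_t)\sqrt V}{\sqrt V}+\frac{2NqP}{q^2+2}+\frac{Pf_1}V\,\hat h^{-1}\Theta[\cos]\hat h^{-\top}.
\end{equation}
The last two terms are $O(1/\rho)$. Modulo $\rho^{-1}\cT+\ell^{-1}\Gamma^{1/2}\cT$, formula \eqref{qV} gives
\begin{equation}\label{heat}
\frac{(\Delta-\partial_t)\sqrt V}{\sqrt V}\equiv(2+40\varpi)\frac{|\nabla\vartheta|^2}{Q^2}+(2-8\varpi)\frac{e^t+\Delta\vartheta}Q.
\end{equation}
This proves the first assertion.

The function $\Gamma$ is bounded where $Q$ is bounded below. It therefore suffices to show that the least eigenvalue of $-\Gamma^{-1}\Sym\cF^c$ has a positive lower limit along every sequence with $Q\to0$. Passing to subsequences, we distinguish three cases.

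\emph{Case 1: $\rho$ stays bounded below.} Then $\varpi\to1$, and $x$ tends to a point other than $0$, with $e^t\to1+\vartheta$. The vector $w$ and the matrices in \eqref{Hhat} and \eqref{conj} are bounded. Directly from the definition of $\cF^c$ and from \eqref{heat},
$$-\cF^c=42\,\frac{|\nabla\vartheta|^2}{Q^2}-6\,\frac{e^t+\Delta\vartheta}Q+o(\Gamma).$$
If the limit point is not critical, the first term dominates. If it is critical, the second term is at least a positive multiple of $1/Q$, by \eqref{critical}. Either way the lower limit is positive.

\emph{Case 2: $\rho\to0$ and $\sigma\to0$.} Now $x\to0$, $e^t+\Delta\vartheta\to1$ and $1/\rho=o(\Gamma)$. Also $\varpi/Q=o(\Gamma)$. Indeed, if $\varpi$ stays bounded below, then $Q$ is at most a multiple of $\rho^2$, whereas $|\nabla\vartheta|^2$ is comparable to $\rho^{1999/1000}$. So \eqref{slack} and \eqref{heat} give $-\Sym\cF^c\ge2\Gamma+o(\Gamma)$.

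\emph{Case 3: $\rho\to0$ and $\sigma$ has a positive limit,} which we again call $\sigma$. Then $\rho\Gamma\to1/\sigma$, $\varpi\to0$, $\rho\,\Delta\sqrt V/\sqrt V\to0$ and $\hat h\hat h^\top\to\Theta[1]$. Let
$$\fg=\lim\rho\,\partial_t\log V,\qquad\fh=\lim\frac{\rho P}q,\qquad\fw=\lim\frac{\rho P\div(\Pi\ba)}{m'V}.$$
Thus $\fg$ is the growth rate of the energy density, and $\fw$ measures the mean work of the pressure. By \eqref{slack} and \eqref{Theta}, we have to prove that
\begin{equation}\label{goal}
-\fg+2N\fh-C_\epsilon\,|2N\fh-\fw|>0.
\end{equation}
In computing the limits we may replace $V$ by $(1+\sigma)^{2k}\sigma^4\rho^{-2\beta}$, $\zeta_\pm$ by $(4\sigma-3)_\pm$, $P$ by $\partial_tq$, and $\chi_0^2$ by
$$\chi(\sigma)=\sigma^{10}(4\sigma-3)_+^{400}.$$
In particular the limits do not depend on $q_0$ or $\mu$. The number $|\fh|$ is bounded by an absolute constant, and
\begin{equation}\label{g}
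\fg=2\beta-4\,\frac{1-\sigma}\sigma-2k\,\frac{1-\sigma}{1+\sigma}\le2\beta-k(1-\sigma).
\end{equation}

If $\sigma\le3/4$, then $\fw=0$. The left side of \eqref{goal} is at least $k/4-2\beta-6N|\fh|$, which is positive for large $k$.

If $\sigma>3/4$, then $q$ may be replaced by $q_0\tau^{-1/20}$, and $\fh=1/(20(2\sigma-1))$. We have $\Pi\ba=m'\chi_0^2V\bb/(100q)$, with $\div\bb\to m$ and $\bb\cdot\nabla\vartheta=(2000+o(1))\vartheta$. Viewing $\sigma$ and the simplified $V$ as homogeneous functions of $(\tau,\vartheta)$, we find
$$\vartheta\,\partial_\vartheta\sigma=-(1-\sigma)(2\sigma-1),\qquad\vartheta\,\partial_\vartheta\log V=-2\beta+(2\sigma-1)\fg.$$
Since $m/2000=2\beta+1/2000$, this yields
\begin{equation}\label{work}
\fw=\chi\fg+\frac\chi{2000(2\sigma-1)}-(1-\sigma)\chi'.
\end{equation}
Hence $\fw\le2\beta+1\le2N\fh$, and the left side of \eqref{goal} equals
$$\fw-\fg-(C_\epsilon-1)(2N\fh-\fw).$$
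The derivative $\chi'$ is bounded, $\chi(1)=1$, and $1-\chi\ge1-\sigma$. So \eqref{g} and \eqref{work} give
$$\fw-\fg\ge\frac1{2000}-C_\beta(1-\sigma)+k(1-\sigma)^2,$$
where $C_\beta$ depends only on $\beta$. For large $k$ this is at least $1/4000$. With $k$ fixed, $2N\fh-\fw$ is bounded for $3/4\le\sigma\le1$. As $C_\epsilon\to1$ when $\epsilon\to0$, inequality \eqref{goal} holds for small $\epsilon$.
\end{proof}

\begin{theorem}\label{sub}
The constants can be chosen so that \eqref{ansatz}, \eqref{vP} and \eqref{Fc} define a subsolution, with $|H|^2\ge\frac12e^{-2Ct}V$.
\end{theorem}

\begin{proof}
Choose $k$ and $\epsilon$ as in Proposition \ref{inequality}, and then $q_0,\mu,\eps_1$ as after \eqref{Fhat}. Take an integer $C\ge C_1+2$. Since $e^t$ is bounded on $\Omega$, condition \eqref{eps} holds for small $\eps_0$.

We have already checked (a), and (c) follows from Proposition \ref{inequality}. Condition (b) follows from Lemma \ref{stable}, \eqref{vbounds}, \eqref{Hhat} and \eqref{conj}. For (d), the nonzero block of $Q^{-3}H_0/|H_0|^2$ is $e^{Ct}Q^{-3}V^{-1/2}\hat H/|\hat H|^2$, where $\hat H$ is taken for $c=0$. It is tame, because $V^{-1/2}=O_s(Q^6)$, $\hat H$ is tame, and $|\hat H|^2={\rm tr}\,\Theta[F_0/V]\ge1/2$. This last bound also gives the lower bound on $|H|^2$.
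\end{proof}

\section{Proof of the main theorem}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{sub} and \ref{exact} give a manifold $M$ and a real analytic solution $u$ for $t<0$. On the set $\{\vartheta\le\tau\}$, the function $V$ is at least a positive multiple of $\tau^{-2\beta}$. For small $\tau$, the part of $M$ above this set has volume comparable to $\tau^{m/2000}=\tau^{2\beta+1/2000}$. Therefore
$$\int_M|u(t)|^r\ge c_r\,\tau^{-(r-2)\beta+1/2000}.$$
Since $\tau/|t|\to1$ as $t\to0$, translating $[-1,0)$ to $[0,1)$ gives \eqref{growth}.

Let $\tilde u$ be a Leray--Hopf solution with the same initial value. On compact subintervals of $[0,1)$, the smooth field $u$ is an admissible test function for $\tilde u$. Combining the resulting identity with the energy inequality for $\tilde u$ and the energy equality for $u$, we obtain the usual weak--strong estimate
$$\|\tilde u(t)-u(t)\|_{L^2}^2\le2\int_0^t\|u(t')\|_{C^1(M)}\,\|\tilde u(t')-u(t')\|_{L^2}^2\,dt'.$$
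By Gronwall's lemma, $\tilde u=u$ on $[0,1)$. For $r=2+2/\beta$, the right side of \eqref{growth} is not integrable near $t=1$. So $\tilde u\notin L^{2+2/\beta}(M\times(t_0,1))$ for every $t_0<1$. As $M$ is compact and $2+2/\beta<3$, the solution $\tilde u$ is not locally in $L^3$, and it is not suitable.
\end{proof}

\begin{remark}{\rm
The obstruction is one of integrability, since \eqref{LEI} holds with equality before the singular time. It persists for test functions that are constant on the fibres of $M\to\T^{m+1}$. Indeed, by \eqref{vbounds},
$$ds(u)=P\,(\div\ba)\cos(q-s)+O(\ell^{77}/Q).$$
If $c>0$ and $\tau$ are small, then $P\div\ba$ is comparable to $\ell^{-20}/\tau$ on $\{\vartheta\le c\tau\}$. For $\phi=2+\sin s$ it follows that $\int_M|u|^2|d\phi(u)|$ is at least a positive multiple of $\tau^{-1-19/2000}$, which is not integrable in time.
}\end{remark}

\section{Appendix: generators with values in a sphere}

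We prove Proposition \ref{sphere} with the help of two known results.
\begin{itemize}
\item[(A)] An integral affine variety over $\R$ has a projective birational resolution of singularities which is an isomorphism over the smooth locus, and to which every regular vector field lifts as a regular vector field. Indeed, derivations extend to the normalization by Seidenberg \cite{Sei}. They lift to the functorial resolution of a normal variety by \cite[Corollary 4.7]{GKK}; see also \cite[Theorem 4.2]{GK}. That resolution is defined over $\R$ and commutes with extension of scalars to $\mathbb C$ \cite[Theorem 3.36]{Kol}.
\item[(B)] If a finitely generated $\R$-algebra has a compact set of real points, then each element that is strictly positive on this set is a sum of squares in the algebra. This is Schm\"udgen's theorem \cite{Schm}, for a set defined by equations.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{sphere}]
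By Lemma \ref{stable}, the given functions lie in a finitely generated algebra $\cA\subset\cT$ which is preserved by the $\delta_j$ and $\delta_t$. To obtain it, start from the listed generators of $\cS$, $\cS'$ and $\cT$. Adjoin the finitely many roots $f^{\pm1/b}$, with $\inf f>0$, that are needed to express the given functions and the derivatives of those generators. Stability follows by induction from $\delta f^{\pm1/b}=\pm b^{-1}f^{\pm1/b}f^{-1}\delta f$.

Let $\cA_0$ be generated by $\tau$ and the sines and cosines of all the angles, including the $x_j$. Its real points form the product of a line and a torus, and $\cX$ is the open subset where $Q>0$ and $\tau<1$. Put $\varrho=Qe^t$. The algebra $\cA[1/\varrho]$ is obtained from $\cA_0$ in finitely many steps, each adjoining $f^{\pm1/b}$ for an earlier element $f$ that is positive on $\cX$. Apart from roots of functions with positive infimum, the roots that occur are
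$$(1-\tau)^{1/2},\quad Q^{1/2},\quad\ell,\quad\gamma,\quad\rho^{16}+Q^8,\quad(Q+|\nabla\vartheta|^2)^{1/2}.$$
All these roots belong to $\cA$, and so do their logarithmic $\delta$-derivatives, after a finite enlargement of $\cA$ of the kind just described.

Adjoin to $\cA$ the positive square root of each root used, and call the result $\cA^+$. It is finitely generated, is preserved by the derivations, and consists of bounded analytic functions. It is an integral domain because $\cX$ is connected. Adjoining a root of an invertible element is an \'etale extension, so $\cA^+[1/\varrho]$ is smooth.

At a real point of $\cA^+[1/\varrho]$, every root used in the construction of $\cA$ is a nonzero square, hence positive. In particular $Q>0$ and $\tau<1$ there. By induction along the construction, this real point agrees on $\cA$ with evaluation at a point of $\cX$. Consequently the generators of $\cA^+$ are bounded on the set of real points with $\varrho\ne0$.

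Let $\tilde{\mathsf X}\to{\rm Spec}\,\cA^+$ be the resolution in (A). It is a closed subvariety of ${\rm Spec}\,\cA^+\times\mathbb P^b$ for some $b$. Since $\tilde{\mathsf X}$ is smooth and irreducible, the real points with $\varrho\ne0$ are dense in $\tilde{\mathsf X}(\R)$ for the Euclidean topology. The generators of $\cA^+$ are therefore bounded on $\tilde{\mathsf X}(\R)$, and this set is compact.

Remove from $\tilde{\mathsf X}$ the locus where the squares of the homogeneous coordinates add up to zero. What remains is an affine variety with the same real points. Its coordinate ring $\tilde\cA\supset\cA^+$ is finitely generated, and by (A) it is preserved by the $\delta_j$ and $\delta_t$. The resolution is an isomorphism where $\varrho\ne0$, so the elements of $\tilde\cA$ are real analytic functions on $\cX$.

Let $f_1,\dots,f_l$ generate $\tilde\cA$. By (B), for a large constant $\Lambda$ there are $g_1,\dots,g_{l'}\in\tilde\cA$ with
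$$\Lambda-\sum_if_i^2=\sum_ig_i^2.$$
Then $Y=(1+\Lambda)^{-1/2}(1,f_1,\dots,f_l,g_1,\dots,g_{l'})$ has length one, and $\R[Y]=\tilde\cA$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} Alp\"oge, L.; Buckmaster, T.; Coiculescu, M. P., Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{CKN} Caffarelli, L.; Kohn, R.; Nirenberg, L., Partial regularity of suitable weak solutions of the Navier--Stokes equations. \emph{Comm. Pure Appl. Math.} 35 (1982), 771--831.

\bibitem{FL} Fang, S.; Luo, D., Constantin and Iyer's representation formula for the Navier--Stokes equations on manifolds. \emph{Potential Anal.} 48 (2018), 181--206.

\bibitem{GK} Graf, P.; Kov\'acs, S. J., An optimal extension theorem for 1-forms and the Lipman--Zariski conjecture, arXiv:1301.7315.

\bibitem{GKK} Greb, D.; Kebekus, S.; Kov\'acs, S. J., Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties. \emph{Compos. Math.} 146 (2010), 193--219.

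\bibitem{Kol} Koll\'ar, J., Lectures on resolution of singularities. Annals of Mathematics Studies, 166. \emph{Princeton University Press}, 2007.

\bibitem{LZZ} Lai, B.; Zhang, R.; Zheng, X., Smooth forward self-similar solutions of the incompressible Navier--Stokes equations in high dimensions, arXiv:2611.22463.

\bibitem{LR} Lei, Z.; Ren, X., A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.

\bibitem{Nash} Nash, J., $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{OpenAI} OpenAI, Finite time blowup for Navier--Stokes, manuscript, September 2026.

\bibitem{Sch77} Scheffer, V., Hausdorff measure and the Navier--Stokes equations. \emph{Comm. Math. Phys.} 55 (1977), 97--112.

\bibitem{Sch85} Scheffer, V., A solution to the Navier--Stokes inequality with an internal singularity. \emph{Comm. Math. Phys.} 101 (1985), 47--85.

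\bibitem{Schm} Schm\"udgen, K., The $K$-moment problem for compact semi-algebraic sets. \emph{Math. Ann.} 289 (1991), 203--206.

\bibitem{Sei} Seidenberg, A., Derivations and integral closure. \emph{Pacific J. Math.} 16 (1966), 167--173.

\bibitem{Tao} Tao, T., On the universality of the incompressible Euler equation on compact manifolds. \emph{Discrete Contin. Dyn. Syst.} 38 (2018), 1553--1565.

\bibitem{TaoNLS} Tao, T., Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system. \emph{Anal. PDE} 11 (2018), 383--438.

\bibitem{TW} Temam, R.; Wang, S., Inertial forms of Navier--Stokes equations on the sphere. \emph{J. Funct. Anal.} 117 (1993), 215--242.

\bibitem{TdL} Torres de Lizaur, F., Chaos in the incompressible Euler equation on manifolds of high dimension. \emph{Invent. Math.} 228 (2022), 687--715.

\bibitem{Wu} Wu, B., Partially regular weak solutions of the Navier--Stokes equations in $\R^4\times[0,\infty[$. \emph{Arch. Ration. Mech. Anal.} 239 (2021), 1771--1808.

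\end{thebibliography}
\end{document}
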